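\documentclass{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{{\mathbb N}}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fix}{Fix}

\begin{document}

\title{Conjugacy in commensurators of free and surface groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the conjugacy problem is unsolvable in the abstract commensurator of a non-abelian free group, and in that of a closed hyperbolic surface group. The same holds for every residually finite hyperbolic group with infinitely many ends or with a hanging surface. We realize reversible machines by homeomorphisms between finite covers, and we prove a finiteness theorem for fixed points at infinity. Topological conjugacy of the boundary maps is shown to be undecidable as well.
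\end{abstract}

\maketitle

\section*{Introduction}

The abstract commensurator $\Comm(\Gamma)$ of a group $\Gamma$ consists of the isomorphisms between finite index subgroups of $\Gamma$, two being identified when they agree on a subgroup of finite index. For a non-abelian free group of finite rank it contains every $\Aut(F_n)$. For a closed hyperbolic surface group it is the baseleaf preserving mapping class group of the universal hyperbolic solenoid \cite{BNS,Odden}. These groups are not finitely generated \cite{BB}, they have finitely generated subgroups that are not residually finite \cite{BS}, and in the free case their normal structure has recently been studied in \cite{BELRVW,LeBoudec}. Their elements are given by finite data, and equality is easy to decide. As far as we know, their conjugacy problems have remained open.

Subgroups with unsolvable conjugacy problem do not settle the matter, because the whole commensurator supplies many more conjugators. We make no attempt to control these. Instead we count fixed points in the boundary $\partial\Gamma$, which no conjugation can change. We construct a sequence of commensurations, indexed by the inputs of a machine. Those coming from accepted inputs are conjugate to a single element having at least three fixed points. Almost all the others have at most two.

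The first half of the paper carries out the construction. In Section \ref{sec:machines} we describe \emph{residue machines}, which compute reversibly by dividing and multiplying one integer. Theorem \ref{machine} provides such a machine in which one run passes through all members of a prescribed recursively enumerable set. Theorem \ref{realize} turns the machine into a homeomorphism between two finite covers, and hence into a commensuration. Steps of the machine then become conjugations, and infinite runs become fixed points at infinity.

The homeomorphism is prescribed only on a subsurface, and we know nothing of what it does elsewhere. The second half of the paper shows that this affects only finitely many inputs. The main tool is Theorem \ref{finiteness}, a finiteness theorem for \emph{wandering} fixed points. It leads to our main result, Theorem \ref{main}, and to the unsolvability of the conjugacy problem (Corollary \ref{conj}). It also shows that one cannot decide whether a commensuration fixes a non-trivial element (Corollary \ref{pcp}). For automorphisms of free groups, by contrast, both fixed subgroups and twisted conjugacy are computable \cite{BM,BMMV}.

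The closest earlier work we know is Carvalho's proof that Post's correspondence problem for free groups is unsolvable \cite{Carvalho}. Treating the discrepancy between two homomorphisms as the queue of a machine is classical for Post's problem. In free groups this discrepancy also underlies the graph of Goldstein and Turner \cite{GT}. Reversible machines were used by Lecerf \cite{Lecerf} and Ruohonen \cite{Ruohonen} to obtain injective morphisms of free monoids, and computing with residues goes back to Minsky \cite{Minsky} and Conway \cite{Conway}. Theorem \ref{finiteness} is modelled on the finiteness theorems for fixed points of automorphisms in \cite{Cooper,Neumann}.

\section{Preliminaries}\label{sec:prelim}

We write $\N=\{0,1,2,\ldots\}$. An oriented edge $e$ has origin $\partial_0e$ and terminus $\partial_1e$. Maps are composed from right to left, and paths from left to right.

\begin{definition}
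A \emph{commensuration} of $\Gamma$ is an isomorphism $\varphi\colon H\to H'$ between finite index subgroups. Two commensurations are \emph{equivalent} if they agree on a finite index subgroup, and the equivalence classes form the group $\Comm(\Gamma)$. This group is unchanged when $\Gamma$ is replaced by a finite index subgroup. As input to an algorithm, $\varphi$ is given by a finite generating set of $H$ together with its image.
\end{definition}

For $g\in\Gamma$ we also write $g$ for the class of the inner automorphism $h\mapsto ghg^{-1}$. Thus in $\Comm(\Gamma)$ we have
\begin{equation}\label{inner}
\varphi\, h\, \varphi^{-1} \ = \ \varphi(h) \qquad\text{for all } h\in H.
\end{equation}
It follows that the double coset $\Gamma\varphi\Gamma$ is the union of the finitely many cosets $\Gamma\varphi g_j$, where $\Gamma=\bigcup_j Hg_j$.

Suppose $\Gamma$ is torsion-free, hyperbolic and non-elementary. Then centralizers of non-trivial elements are cyclic, so $\Gamma$ embeds in $\Comm(\Gamma)$ and has unique roots. In particular, two commensurations are equivalent exactly when they agree on the intersection of their domains. This solves the word problem.

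A commensuration $\varphi$ of a hyperbolic group is a quasi-isometry, so it induces a homeomorphism of $\partial\Gamma$. If elements $x_i$ of its domain converge to $\xi\in\partial\Gamma$, then $\varphi(x_i)$ converges to $\varphi(\xi)$. This gives an action of $\Comm(\Gamma)$ on $\partial\Gamma$ extending that of $\Gamma$. We denote by $\Fix(\varphi)$ the set of fixed points of $\varphi$ in $\partial\Gamma$.

Fix a Cayley graph of $\Gamma$ and a visual metric on $\partial\Gamma$ based at $1$. A vertex is an \emph{$R$-centre} of three distinct points of $\partial\Gamma$ if each two of them are joined by a geodesic passing within $R$ of that vertex. We use the following standard facts; see \cite[Chapter III.H]{BH} and \cite{Bowditch}.
\begin{enumerate}
\item[(H1)] There is a constant $R_0$ such that if $\xi,\eta,\zeta$ are distinct, then every geodesic from $\eta$ to $\xi$ contains an $R_0$-centre of the triple.
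\item[(H2)] The group $\Gamma$ acts properly discontinuously on the space of triples of distinct points. For each $R$, the triples having $1$ as an $R$-centre form a relatively compact subset.
\item[(H3)] Quasi-geodesic rays with the same limit are at finite Hausdorff distance. For geodesic rays starting at most $R_0$ apart, this distance is uniformly bounded.
\item[(H4)] For each $R$ there is $\varepsilon>0$ such that the endpoints of any geodesic passing within $R$ of $1$ are at least $\varepsilon$ apart.
\end{enumerate}

\begin{definition}
A group has a \emph{hanging surface} if some finite index subgroup is the fundamental group of a finite graph of groups with a vertex of the following kind. Its group is $\pi_1(S)$, for a compact orientable surface $S$ with $\chi(S)<0$, and every incident edge group is conjugate into a boundary subgroup. We allow $S$ to be closed, with no incident edges.

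A group is \emph{flexible} if it is hyperbolic and residually finite, and either has infinitely many ends or has a hanging surface. Non-abelian free groups of finite rank and closed hyperbolic surface groups are flexible.
\end{definition}

Let $\Sigma_\kappa$ be the compact orientable surface of genus $\kappa$ with one boundary component.

\begin{lemma}\label{model}
Let $\Gamma$ be flexible and let $\kappa\geq 1$. Then $\Gamma$ has a torsion-free finite index subgroup of the form $\pi_1(\Sigma_\kappa\cup Y)$, where $Y$ is a connected complex meeting $\Sigma_\kappa$ in $\partial\Sigma_\kappa$.
\end{lemma}

\begin{proof}
A hyperbolic group has finitely many conjugacy classes of finite subgroups, so $\Gamma$ is virtually torsion-free.

Suppose $\Gamma$ has infinitely many ends. By Stallings' theorem, a torsion-free finite index subgroup is a free product $P_1*P_2$ of infinite groups. Choose large finite quotients $Q_i$ of $P_i$. The kernel of $P_1*P_2\to Q_1\times Q_2$ has a free factor which is free of rank $(|Q_1|-1)(|Q_2|-1)$, so we may write it as $F_{2\kappa}*P$. Take $Y$ to be the wedge of $\partial\Sigma_\kappa$ and a complex with fundamental group $P$.

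Now suppose there is a hanging surface $S$, with $b\geq 0$ boundary components. Realize the graph of groups by a complex in which $S$ meets the rest only along $\partial S$. By residual finiteness this complex has a finite regular cover, with torsion-free fundamental group, in which a component $\widehat S$ over $S$ has degree $d\geq4\kappa$ and each boundary curve of $\widehat S$ has degree at least $2b$. Then $\widehat S$ has at most $d/2$ boundary curves, and $\chi(\widehat S)\leq -d$. Hence its genus is at least $1+d/4>\kappa$. Choose a copy of $\Sigma_\kappa$ in the interior of $\widehat S$, and let $Y$ be the closure of its complement in the cover.
\end{proof}

\section{Residue machines}\label{sec:machines}

\begin{definition}
A \emph{residue machine} is a finite directed graph, whose vertices and edges we call \emph{nodes} and \emph{arrows}, with the following data. Each node $\nu$ has a \emph{modulus} $d\geq1$ and is of one of two types.
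\begin{itemize}
\item A \emph{splitter} has at most one incoming arrow, and its outgoing arrows carry distinct residues in $\{0,\ldots,d-1\}$. We put $(p_\nu,q_\nu)=(d,1)$.
\item A \emph{merger} has at most one outgoing arrow, and its incoming arrows carry distinct residues in $\{0,\ldots,d-1\}$. We put $(p_\nu,q_\nu)=(1,d)$.
\end{itemize}
For an arrow $e$, let $s(e)$ be its residue at $\partial_0e$ if that node is a splitter, and $0$ otherwise. Let $r(e)$ be its residue at $\partial_1e$ if that node is a merger, and $0$ otherwise.

A \emph{configuration} is a pair $(e,n)$, where $e$ is an arrow and $n\in\N$. We call $(e',n')$ the \emph{successor} of $(e,n)$ if $\partial_1e=\partial_0e'=\nu$ and there is $t\in\N$ with
\begin{equation}\label{step}
n \ = \ p_\nu t+s(e'), \qquad n' \ = \ q_\nu t+r(e).
\end{equation}
\end{definition}

A splitter divides by its modulus and sends the quotient along the arrow named by the remainder. A merger does the opposite. Every configuration has at most one successor and at most one predecessor. The \emph{run} from a configuration is the sequence obtained by taking successors as long as possible. The \emph{reverse} of a machine is formed by reversing all arrows and exchanging splitters with mergers. It performs the same steps backwards.

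A node of modulus $1$ is a \emph{relay}. It has at most one incoming and one outgoing arrow, and it leaves $n$ unchanged. A machine is \emph{simple} if every arrow has a relay as an endpoint, and no two arrows have both the same origin and the same terminus. Any machine becomes simple when a relay is inserted in each arrow.

\begin{theorem}\label{machine}
Let $K\subseteq\N$ be non-empty and recursively enumerable. There is a connected simple residue machine with arrows $e_*$ and $e_{\mathrm{in}}$ having the following properties, where $u_*=(e_*,1)$ and $u_m=(e_{\mathrm{in}},2^m)$.
\begin{enumerate}
\item[\textup{(i)}] Both endpoints of $e_*$ are relays, and $\nu_*=\partial_0e_*$ has no incoming arrow.
\item[\textup{(ii)}] The run from $u_*$ is infinite and contains $u_m$ for every $m\in K$.
\item[\textup{(iii)}] The runs from the $u_m$ with $m\notin K$ are infinite and pairwise disjoint, and none of them repeats a configuration.
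\end{enumerate}
\end{theorem}

We prepare for the proof by explaining how to program these machines. Regard a positive integer $n=2^{x_1}3^{x_2}5^{x_3}\cdots$ as a list of \emph{counters} $x_i$. If $\pi$ is the prime belonging to a counter $x$, we have four basic pieces.
\begin{itemize}
\item A merger of modulus $\pi$, using only the residue $0$, \emph{increments} $x$.
\item Its reverse \emph{decrements} $x$.
\item A \emph{branch} on $x$ consists of a splitter of modulus $\pi$ followed by two mergers of modulus $\pi$. The arrow with residue $0$ goes to the first merger and the others go to the second, each keeping its residue. The number $n$ emerges unchanged, by the first exit if $x>0$ and by the second if $x=0$.
\item A \emph{join} on $x$ is the reverse of a branch. It has a positive entry, a zero entry, and one exit.
\end{itemize}
A \emph{chart} is obtained by connecting exits of such pieces to entries, each being used at most once. The next lemma is Bennett's method of computing and then uncomputing \cite{Bennett}, which Morita adapted to counter machines \cite{Morita}.

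\begin{lemma}\label{test}
For every recursive set $W\subseteq\N^2$ there is a chart with one entry and two exits that behaves as follows. When entered with all counters other than $x_1,x_2$ equal to zero, it is left with all counters restored, by the first exit if $(x_1,x_2)\in W$ and by the second otherwise.
\end{lemma}

\begin{proof}
By \cite{Minsky} there is a counter program, made of increments, decrements and branches, that halts on each such input and ends with $x_3>0$ exactly when $(x_1,x_2)\in W$. It fails to be a chart only at the points where two arrows run together. We replace each of these by a chart that records which arrow was used. This requires two new counters $y$ and $z$.

Consider the following loop. Enter a join on $z$ at its zero entry. Leave by exit $0$ if $y=0$, and otherwise decrement $y$. Leave by exit $1$ if now $y=0$, and otherwise decrement $y$, increment $z$, and return to the positive entry of the join. This loop takes $(y,0)$ to $(0,\lfloor y/2\rfloor)$, and the exit used is the parity of $y$. Follow each exit by a second loop: enter a join on $y$ at its zero entry, leave if $z=0$, and otherwise decrement $z$, increment $y$, and return to the positive entry. The combined chart takes $(y,0)$ to $(\lfloor y/2\rfloor,0)$. Its reverse has entries $0$ and $1$ and a single exit, and from entry $i$ it takes $(y,0)$ to $(2y+i,0)$. This is the required replacement.

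We now have a chart $C$ that computes $x_3$. Follow $C$ by a branch on $x_3$, and follow each exit of the branch by a copy of the reverse of $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{machine}]
Choose a recursive set $W\subseteq\N^2$ whose projection to the first coordinate is injective with image $K$. Choose also a computable path in $\N^2$ that starts at $(0,0)$, takes unit steps, and visits every point once. Let $\sigma$ be its successor function. We use four \emph{modes} $\mathsf O,\mathsf S,\mathsf D,\mathsf U$, and define a partial map $f$ on triples $(\text{mode},m,t)$ by
\begin{align*}
f(\mathsf O,0,0)&=(\mathsf S,0,0),\\
f(\mathsf S,m,t)&=\begin{cases}(\mathsf S,\sigma(m,t))&\text{if }(m,t)\notin W,\\ (\mathsf D,m,t)&\text{if }(m,t)\in W,\end{cases}\\
f(\mathsf D,m,t)&=\begin{cases}(\mathsf D,m,t-1)&\text{if }t>0\text{ and }(m,t-1)\notin W,\\ (\mathsf U,m,0)&\text{if }t=0,\end{cases}\\
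f(\mathsf U,m,t)&=\begin{cases}(\mathsf U,m,t+1)&\text{if }(m,t)\notin W,\\ (\mathsf S,\sigma(m,t))&\text{if }(m,t)\in W.\end{cases}
\end{align*}
By inspection $f$ is injective. The orbit of $(\mathsf O,0,0)$ follows the path $\sigma$. On reaching a point $(m,t)\in W$ it counts $t$ down to zero, counts up again until it finds that point, and resumes. So it is infinite and contains $(\mathsf U,m,0)$ for all $m\in K$. For $m\notin K$, the orbit of $(\mathsf U,m,0)$ consists of the triples $(\mathsf U,m,t)$ with $t\in\N$.

There are finitely many kinds of move made by $f$. Each is specified by the old mode, the new mode, and a displacement that is zero or a unit vector. The set of pairs $(m,t)$ at which a given move occurs is recursive. Take one arrow for each mode, and store $(m,t)$ in $(x_1,x_2)$. After the arrow of a mode, place a succession of charts from Lemma \ref{test} that sorts the pairs according to the move to be made. Then carry out the displacement by an increment or decrement. For moves with the same new mode, the sets of resulting pairs are recursive, and they are disjoint because $f$ is injective. So a succession of reversed charts from Lemma \ref{test} leads all these moves into the arrow of the new mode. The resulting machine simulates $f$, and it visits the four mode arrows only between steps of $f$.

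Let the arrow of mode $\mathsf O$ start at a new relay $\nu_*$, and delete any unused exits and entries. Insert a relay in each arrow, and keep the component containing $\nu_*$. Let $e_*$ and $e_{\mathrm{in}}$ be the first halves of the arrows of modes $\mathsf O$ and $\mathsf U$. Then (i) and (ii) hold.

For $m\notin K$, the run from $u_m$ is infinite and passes through $e_{\mathrm{in}}$ with the successive values $2^m3^t$, $t=0,1,2,\ldots$. Since predecessors are unique, a run that repeats a configuration returns to its first one. For the same reason, if two runs meet then one contains the first configuration of the other. Neither happens here, which proves (iii).
\end{proof}

\section{Existence of commensurations}\label{sec:realize}

Throughout this section and the next, we fix a machine as in Theorem \ref{machine}. Let $F$ be the free group on two letters $a,z$ and one further letter $b_\nu$ for each node $\nu$. Let $\kappa$ be its rank.

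\begin{definition}
Let $\Delta$ be the graph obtained from the machine by adding a loop $\ell_\nu$ at each node $\nu$. We give each edge of $\Delta$ an \emph{input} $\iota$ and an \emph{output} $\omega$ in $F$ by
\begin{equation}\label{labels}
\begin{aligned}
\iota(\ell_\nu)&=a^{p_\nu}, &\qquad \omega(\ell_\nu)&=a^{q_\nu},\\
\iota(e)&=a^{s(e)}\,b_{\partial_0e}, & \omega(e)&=b_{\partial_1e}\,a^{r(e)},
\end{aligned}
\end{equation}
with one exception: we put $\omega(e_*)=b_{\nu_*}\,a\,b_{\partial_1e_*}$. Both labellings extend multiplicatively to paths.
\end{definition}

\begin{theorem}\label{realize}
Let $\Gamma=\pi_1(\Sigma_\kappa\cup Y)$, where $Y$ is a connected complex meeting $\Sigma_\kappa$ in $\partial\Sigma_\kappa$. Then $F$ embeds in $\Gamma$ as a retract, in such a way that some commensuration $\theta$ of $\Gamma$ satisfies
\[\theta(\iota(\lambda)) \ = \ \omega(\lambda)\]
for every loop $\lambda$ in $\Delta$ based at $\nu_*$. In particular each such $\iota(\lambda)$ lies in the domain of $\theta$.
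\end{theorem}

The first step is to show that the correspondence $\iota(\lambda)\mapsto\omega(\lambda)$ comes from a homeomorphism of surfaces. Recall that a cyclic order on the half-edges at each vertex of a graph determines a thickening of the graph to an oriented surface. Collapsing a subtree, with the induced cyclic order at the new vertex, does not change this surface.

Let $\mathcal R$ be the rose whose edges are the basis letters of $F$. Draw a neighborhood of its vertex in the plane so that the edge $a$ runs through the vertex from left to right. All other edges are to leave upwards and arrive from below. We choose their left-to-right orders subject to two rules.
\begin{enumerate}
\item[(R1)] For each splitter $\nu$, the edges $b_{\partial_1e}$ with $\partial_0e=\nu$ leave in order of increasing $s(e)$.
\item[(R2)] For each merger $\nu$, the edges $b_{\partial_0e}$ with $\partial_1e=\nu$ arrive in order of decreasing $r(e)$.
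\end{enumerate}
The rules say nothing at relays. Every neighbor of any other node is a relay, and so has at most one incoming and one outgoing arrow. Hence different splitters constrain disjoint sets of letters, as do different mergers, and the rules can be met. A graph immersed in $\mathcal R$ inherits cyclic orders from $\mathcal R$.

\begin{lemma}\label{ribbon}
There are graphs $\Delta_\iota$ and $\Delta_\omega$ immersed in $\mathcal R$, and homotopy equivalences from $\Delta$ to each of them, such that the composite maps $\Delta\to\mathcal R$ are given by $\iota$ and $\omega$. The resulting homotopy equivalence $\Delta_\iota\simeq\Delta_\omega$ is induced by an orientation preserving homeomorphism of the thickenings.
\end{lemma}

\begin{proof}
To form $\Delta_\iota$, replace each node $\nu$ and its loop by a cycle of $p_\nu$ edges labelled $a$, with consecutive vertices $\nu[i]$, $i \bmod p_\nu$. Replace each arrow $e$ from $\nu$ to $\nu'$ by an edge labelled $b_\nu$ from $\nu[s(e)]$ to $\nu'[0]$. At most one of the latter edges leaves any vertex. Those entering a given vertex have distinct labels because the machine is simple. Thus $\Delta_\iota$ is immersed.

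To form $\Delta_\omega$, use cycles of length $q_\nu$, and replace $e$ by an edge labelled $b_{\nu'}$ from $\nu[0]$ to $\nu'[-r(e)]$. For $e_*$ use instead a path of length three labelled $\omega(e_*)$. By the symmetric argument, and because the endpoints of $e_*$ are relays, $\Delta_\omega$ is immersed.

In $\Delta_\iota$ collapse each path $\nu[0],\nu[1],\ldots,\nu[p_\nu-1]$. In $\Delta_\omega$ collapse each path $\nu[1-q_\nu],\ldots,\nu[-1],\nu[0]$, and erase the two interior vertices of the path replacing $e_*$. Both operations yield $\Delta$. The homotopy inverses that send $\nu$ to $\nu[0]$ give the labels $\iota$ and $\omega$.

It remains to compare the two cyclic orders at a node $\nu$ of $\Delta$. In both, the loop $\ell_\nu$ is horizontal, with the outgoing arrows above it and the incoming arrows below. If $\nu$ is a splitter, the outgoing arrows appear in order of increasing $s(e)$. This holds for $\Delta_\iota$ by construction and for $\Delta_\omega$ by (R1). If $\nu$ is a merger, the incoming arrows appear in order of decreasing $r(e)$. This holds for $\Delta_\omega$ by construction and for $\Delta_\iota$ by (R2). In each case there is at most one arrow on the other side. So the cyclic orders agree.
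\end{proof}

\begin{proof}[Proof of Theorem \ref{realize}]
Let $S$ be the thickening of $\mathcal R$. Its double $DS$ is a closed orientable surface of genus $\kappa$. Identify $\Sigma_\kappa$ with the complement in $DS$ of the interior of a disc $B$ lying in the second half of the double. Put $Z=\Sigma_\kappa\cup Y$. Mapping $Y$ into $B$, and then folding $DS$ onto $S$, gives a retraction $Z\to S$. Hence $F=\pi_1(S)$ is a retract of $\Gamma$.

We complete the two immersions to coverings, following Hall and Stallings \cite{Stallings}. Add isolated vertices to $\Delta_\iota$ and $\Delta_\omega$ so that both have the same number $N$ of vertices. Each basis letter defines a partial injection of the vertex set, which we extend to a permutation. The letter $z$ has not been used, so we may let it act as an $N$-cycle. This gives connected $N$-fold covers $\mathcal R_\iota\supseteq\Delta_\iota$ and $\mathcal R_\omega\supseteq\Delta_\omega$ of $\mathcal R$. Let $S_\iota,S_\omega$ be the corresponding covers of $S$, and let $Z_\iota,Z_\omega$ be their pullbacks under the retraction. The space $Z_\iota$ is the double $DS_\iota$ with each of the $N$ lifts of $B$ replaced by a copy of $Y$, and similarly for $Z_\omega$.

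Let $A_\iota$ be a regular neighborhood of $\Delta_\iota$ in the interior of $S_\iota$. The complement of $\mathcal R_\iota$ in $S_\iota$ is a collar of the boundary, so every component of $S_\iota-A_\iota$ meets $\partial S_\iota$. The second half of the double is connected. Therefore $DS_\iota-A_\iota$ is connected. The same is true of $DS_\omega-A_\omega$, where $A_\omega$ is defined in the same way.

Lemma \ref{ribbon} gives an orientation preserving homeomorphism $A_\iota\to A_\omega$, which we may take to preserve the base point $\nu_*[0]$. The closures of the two complements are connected oriented surfaces with the same number of boundary curves and the same Euler characteristic, namely $2N(1-\kappa)-\chi(\Delta)$. So the homeomorphism extends to $DS_\iota\to DS_\omega$. Since the complements are connected, we may choose the extension to carry the $N$ lifts of $B$ to the $N$ lifts of $B$, compatibly with their projections to $B$. It then defines a homeomorphism $Z_\iota\to Z_\omega$. Let $\theta$ be the induced isomorphism of fundamental groups.
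\end{proof}

\section{Runs and fixed points}\label{sec:runs}

Let $\Gamma$ and $\theta$ be as in Theorem \ref{realize}, and assume that $\Gamma$ is torsion-free and hyperbolic. Being a retract, $F$ is quasi-isometrically embedded in $\Gamma$. Thus the prefixes of an infinite reduced word in $F$ form a quasi-geodesic ray in $\Gamma$. We identify the word with the limit of this ray in $\partial\Gamma$. Distinct words have distinct limits.

For each node $\nu$ choose a path $\beta_\nu$ in $\Delta$ from $\nu_*$ to $\nu$, with $\beta_{\nu_*}$ trivial, and put
\[\theta_\nu \ = \ \omega(\beta_\nu)^{-1}\,\theta\,\iota(\beta_\nu) \ \in \ \Gamma\theta\Gamma.\]
Let $\gamma$ be any path from $\nu$ to $\nu'$. Applying \eqref{inner} and Theorem \ref{realize} to the loop $\beta_\nu\gamma\beta_{\nu'}^{-1}$, we get
\begin{equation}\label{cocycle}
\theta_\nu\,\iota(\gamma) \ = \ \omega(\gamma)\,\theta_{\nu'}.
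\end{equation}

\begin{example}\label{bs}
Taking $\gamma=\ell_\nu$ gives the Baumslag--Solitar relation $\theta_\nu a^{p_\nu}\theta_\nu^{-1}=a^{q_\nu}$. Conjugation by $\theta_\nu$ therefore divides exponents of $a$ at a splitter and multiplies them at a merger. Since $\nu_*$ is a relay, $\theta$ commutes with $a$.
\end{example}

\begin{definition}
For a configuration $c=(e,n)$ with $\partial_1e=\nu$, put
\[w(c) \ = \ a^n\,b_\nu\,a^{r(e)} \ \in \ F, \qquad \Theta_c \ = \ w(c)\,\theta_\nu \ \in \ \Gamma\theta\Gamma.\]
\end{definition}

\begin{lemma}\label{steps}
If $c'$ is the successor of $c=(e,n)$ and $\nu=\partial_1e$, then
\[\Theta_{c'} \ = \ (a^nb_\nu)^{-1}\,\Theta_c\,(a^nb_\nu).\]
Also $\Theta_{u_*}=b_{\nu_*}^{-1}\,\theta\,b_{\nu_*}$.
\end{lemma}

\begin{proof}
Let $c'=(e',n')$ and $\nu'=\partial_1e'$, and let $t$ be as in \eqref{step}. Note that $e'\neq e_*$, since no arrow enters $\nu_*$. For the path $\gamma=\ell_\nu^t\,e'$ we have $\iota(\gamma)=a^nb_\nu$, and
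\begin{equation}\label{queue}
w(c)\,\omega(\gamma) \ = \ a^nb_\nu\,a^{r(e)+q_\nu t}\,b_{\nu'}a^{r(e')} \ = \ \iota(\gamma)\,w(c').
\end{equation}
Together with \eqref{cocycle} this gives $\Theta_c\,\iota(\gamma)=\iota(\gamma)\,\Theta_{c'}$. The last assertion is \eqref{cocycle} for the path $e_*$, since $\iota(e_*)=b_{\nu_*}$ and $\omega(e_*)=b_{\nu_*}w(u_*)$.
\end{proof}

Suppose the run from $c$ is infinite. Write it as $c_k=(e_k,n_k)$, $k\geq0$, with $c_0=c$, and put $\nu_k=\partial_1e_k$. The \emph{trace} of the run is the infinite word
\[\xi_c \ = \ a^{n_0}b_{\nu_0}\,a^{n_1}b_{\nu_1}\,a^{n_2}b_{\nu_2}\cdots \ \in \ \partial\Gamma.\]
Let $g_k$ be its prefix $a^{n_0}b_{\nu_0}\cdots a^{n_{k-1}}b_{\nu_{k-1}}$. By Lemma \ref{steps} we have $g_k^{-1}\Theta_cg_k=\Theta_{c_k}$.

\begin{lemma}\label{fixed}
If the run from $c$ is infinite then $\xi_c\in\Fix(\Theta_c)$.
\end{lemma}

\begin{proof}
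Concatenating the paths in \eqref{queue} gives a path $\gamma_k$ from $\nu_0$ to $\nu_k$ with
\[\iota(\gamma_k)=g_k, \qquad w(c)\,\omega(\gamma_k)=g_k\,w(c_k).\]
Restrict to an infinite set of indices $k$ on which $\nu_k$ is constant, and let $\beta$ be a path from that node back to $\nu_0$. The commensuration $\theta_{\nu_0}$ has a representative taking $\iota(\lambda)$ to $\omega(\lambda)$ for all loops $\lambda$ at $\nu_0$. Using the loops $\gamma_k\beta$, we see that a representative of $\Theta_c$ takes
\[g_k\,\iota(\beta) \quad\text{to}\quad g_k\,w(c_k)\,\omega(\beta)\,w(c)^{-1}.\]
The words $g_k$ and $w(c_k)$ are positive, and the remaining factors do not depend on $k$. So both sequences converge to $\xi_c$.
\end{proof}

\begin{lemma}\label{meet}
If the runs from $c$ and $c'$ are infinite and $g\xi_c=\xi_{c'}$ for some $g\in\Gamma$, then the two runs have a configuration in common.
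\end{lemma}

\begin{proof}
By (H3), the $g$-translates of the prefixes of $\xi_c$ lie at bounded distance from the prefixes of $\xi_{c'}$. Apply the retraction $\rho\colon\Gamma\to F$. It follows that $\rho(g)\xi_c=\xi_{c'}$ in $\partial F$, so the two words have a common tail. After a shift of indices, the sequences $(n_k,\nu_k)$ of the two runs therefore agree for large $k$. Since the machine is simple, $e_k$ is determined by $\nu_{k-1}$ and $\nu_k$.
\end{proof}

\section{Wandering fixed points}\label{sec:wander}

In this section $\Gamma$ is any torsion-free non-elementary hyperbolic group, and $\theta$ is any element of $\Comm(\Gamma)$, until Lemma \ref{wander}.

\begin{definition}
A point $\xi\in\Fix(\varphi)$ is a \emph{wandering} fixed point of $\varphi\in\Comm(\Gamma)$ if there is a quasi-geodesic ray $x_0,x_1,\ldots$ in $\Gamma$, converging to $\xi$, such that the sequence $x_i^{-1}\varphi x_i$ takes each value only finitely often.
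\end{definition}

\begin{theorem}\label{finiteness}
Consider the pairs $(\varphi,\xi)$ in which $\varphi\in\Gamma\theta\Gamma$ has at least three fixed points and $\xi$ is a wandering fixed point of $\varphi$. These pairs lie in finitely many orbits of the action $g\cdot(\varphi,\xi)=(g\varphi g^{-1},g\xi)$ of $\Gamma$.
\end{theorem}

\begin{proof}
For each $R$ let $C_R$ be the closure of the set of triples having $1$ as an $R$-centre, and let $\Phi_R$ be the set of elements of $\Gamma\theta\Gamma$ that fix each point of some triple in $C_R$. We claim that $\Phi_R$ is finite. Recall that $\Gamma\theta\Gamma$ is a finite union of cosets $\Gamma\psi_j$. If $g\psi_j\in\Phi_R$, then $g$ moves the compact set $\psi_j(C_R)$ so that it meets the compact set $C_R$. By (H2) there are only finitely many such $g$, which proves the claim.

Now let $(\varphi,\xi)$ be one of our pairs, with ray $(x_i)$. Choose $\eta\in\Fix(\varphi)$ different from $\xi$, and a geodesic $L$ from $\eta$ to $\xi$. For each $\zeta\in\Fix(\varphi)-\{\xi,\eta\}$, use (H1) to choose an $R_0$-centre $v(\zeta)\in L$ of $(\xi,\eta,\zeta)$. There is at least one such $\zeta$.

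Suppose the vertices $v(\zeta)$ accumulate at $\xi$. By (H3) there is $R$ such that, for infinitely many $i$, the vertex $x_i$ is an $R$-centre of one of these triples. For each such $i$ we have $x_i^{-1}\varphi x_i\in\Phi_R$. This is impossible because $\xi$ is wandering.

So there is a last vertex $v(\zeta_0)$ along $L$. Translating the pair, we may assume that $v(\zeta_0)=1$. Then $\varphi$ belongs to the finite set $\Phi_{R_0}$. For each $\zeta\in\Fix(\varphi)-\{\xi,\eta\}$, some geodesic from $\zeta$ to $\xi$ passes within $R_0$ of $v(\zeta)$. The subray of $L$ from $v(\zeta)$ to $\xi$ contains $1$. By (H3), that geodesic therefore passes within a uniformly bounded distance of $1$. The geodesic $L$ does so too. By (H4), every other fixed point of $\varphi$ is at distance at least $\varepsilon$ from $\xi$, where $\varepsilon>0$ depends only on $\Gamma$. Since $\partial\Gamma$ is compact, a given $\varphi$ has only finitely many fixed points $\xi$ with this property.
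\end{proof}

\begin{lemma}\label{commute}
If $\varphi$ has a wandering fixed point and commutes with some $g\in\Gamma-\{1\}$, then $\varphi$ has at least three fixed points.
\end{lemma}

\begin{proof}
The two endpoints $g^{\pm\infty}$ are fixed by $\varphi$, so it suffices to show that neither is wandering. By (H3), a quasi-geodesic ray converging to one of them has the form $x_i=g^{j_i}y_i$, with the $y_i$ in a finite set. Then $x_i^{-1}\varphi x_i=y_i^{-1}\varphi y_i$ takes only finitely many values.
\end{proof}

We now return to the setting of Section \ref{sec:runs}.

\begin{lemma}\label{wander}
If the run from $c$ is infinite and repeats no configuration, then $\xi_c$ is a wandering fixed point of $\Theta_c$.
\end{lemma}

\begin{proof}
The point is fixed by Lemma \ref{fixed}. We use the ray of prefixes of $\xi_c$. Each prefix has the form $x=g_ka^j$ with $0\leq j\leq n_k$. Put $\nu=\nu_k$, and write $j=p_\nu t+i$ with $0\leq i<p_\nu$. By Lemma \ref{steps} and Example \ref{bs},
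\[x^{-1}\Theta_c\,x \ = \ a^{-j}\,\Theta_{c_k}\,a^j \ = \ \bigl(a^{n_k-j}\,b_\nu\,a^{r(e_k)+q_\nu t}\bigr)\,\theta_\nu\,a^i.\]
Suppose infinitely many prefixes give the same element. Then two of them have different values of $k$ but the same $e_k$ and the same $i$. Since $\Gamma$ embeds in $\Comm(\Gamma)$, their words in parentheses are equal. So they have the same $n_k-j$ and the same $t$, and hence the same $n_k$. Thus the run repeats a configuration.
\end{proof}

\section{The conjugacy problem}\label{sec:conj}

We can now assemble the preceding results. The exceptional set in the next theorem depends on the extension chosen in the proof of Theorem \ref{realize}. We do not need to compute it, since a finite set has no effect on decidability.

\begin{theorem}\label{main}
Let $\Gamma$ be a flexible group and let $K\subseteq\N$ be non-empty and recursively enumerable. There are an element $a\in\Gamma$ of infinite order, and elements $\theta\in\Comm(\Gamma)$ and $\psi\in\Gamma\theta\Gamma$, such that the commensurations $\psi_m=a^{2^m}\psi$ have the following properties.
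\begin{enumerate}
\item[\textup{(i)}] The element $\theta$ commutes with $a$ and has at least three fixed points in $\partial\Gamma$.
\item[\textup{(ii)}] If $m\in K$, then $\psi_m$ is conjugate to $\theta$ by an element of $\Gamma$.
\item[\textup{(iii)}] For all but finitely many $m\notin K$, the element $\psi_m$ has at most two fixed points in $\partial\Gamma$ and commutes with no element of $\Gamma$ of infinite order.
\end{enumerate}
\end{theorem}

\begin{proof}
Take the machine of Theorem \ref{machine}, and let $\kappa$ be the rank of the associated free group $F$. It suffices to prove the theorem for a finite index subgroup of $\Gamma$. So by Lemma \ref{model} we may assume that $\Gamma$ is torsion-free and that Theorem \ref{realize} applies. Let $\theta$ be the commensuration it provides. Put $\nu=\partial_1e_{\mathrm{in}}$ and $\psi=b_\nu\,a^{r(e_{\mathrm{in}})}\,\theta_\nu$, so that $\psi_m=\Theta_{u_m}$.

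By Example \ref{bs}, $\theta$ commutes with $a$ and therefore fixes $a^{\pm\infty}$. By Lemmas \ref{steps} and \ref{fixed} it also fixes $b_{\nu_*}\xi_{u_*}$. This proves (i). If $m\in K$ then $u_m$ lies on the run from $u_*$, so Lemma \ref{steps} gives (ii).

Let $m\notin K$. By Theorem \ref{machine}(iii) and Lemma \ref{wander}, $\xi_{u_m}$ is a wandering fixed point of $\psi_m$. The runs from these configurations $u_m$ are pairwise disjoint, so by Lemma \ref{meet} the points $\xi_{u_m}$ lie in distinct $\Gamma$-orbits. Theorem \ref{finiteness} now shows that only finitely many of these $\psi_m$ have three or more fixed points. By Lemma \ref{commute}, the others commute with no non-trivial element of $\Gamma$.
\end{proof}

\begin{corollary}\label{conj}
Let $\Gamma$ be flexible, for example a non-abelian free group of finite rank or a closed hyperbolic surface group. There is $\theta\in\Comm(\Gamma)$ such that no algorithm decides whether a given commensuration is conjugate to $\theta$ in $\Comm(\Gamma)$. The same is true of conjugacy in the quasi-isometry group of $\Gamma$, and of topological conjugacy of the induced homeomorphisms of $\partial\Gamma$.
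\end{corollary}

\begin{proof}
Apply Theorem \ref{main} with $K$ not recursive. Finite data for $\psi_m$ can be computed from $m$, using fixed data for $a$ and $\psi$. Each of the three relations is implied by conjugacy under $\Gamma$, and each preserves the number of fixed points in $\partial\Gamma$. So in each case the set of $m$ for which $\psi_m$ is conjugate to $\theta$ is the union of $K$ and a finite set. This set is not recursive.
\end{proof}

\begin{remark}
For a closed orientable surface, the commensurations above preserve the orientation of the circle $\partial\Gamma$. The corollary therefore applies to the orientation preserving commensurator too. It says nothing about the commensurator of a uniform lattice inside the automorphism group of a tree, because $\theta$ is not an isometry. We have not settled the conjugacy problem for that group.
\end{remark}

Our last statement concerns Post's correspondence problem, which asks whether two homomorphisms agree on some non-trivial element. For free groups this problem is unsolvable by \cite{Carvalho}. The construction above gives unsolvability for a very restricted class of pairs, and for surface groups also.

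\begin{corollary}\label{pcp}
Let $\Gamma$ be a torsion-free flexible group. There is a finite index subgroup $H\leq\Gamma$ such that no algorithm decides, given an injective homomorphism $f\colon H\to\Gamma$ with image of finite index, whether $f(h)=h$ for some $h\neq1$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} with $K$ not recursive, and let $H$ be the domain of a representative of $\psi$. Define $f_m(h)=a^{2^m}\psi(h)\,a^{-2^m}$. By \eqref{inner}, an element $h\in H$ satisfies $f_m(h)=h$ exactly when it commutes with $\psi_m$. Every non-trivial element of $\Gamma$ has a non-trivial power in $H$. So $f_m$ fixes a non-trivial element for every $m\in K$, and for only finitely many $m\notin K$.
\end{proof}

\end{document}
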